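\documentclass[11pt]{amsart}
\usepackage{fullpage, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathfrak{c}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\z}{\mathcal{Z}}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\DeclareMathOperator{\G}{gen}
\DeclareMathOperator{\Dc}{dec}
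\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Injectivity and hyperfiniteness]{On cardinal invariants and hyperfiniteness \\ for injective von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the question of whether every injective von Neumann algebra $\M$ is generated by an increasing net of finite-dimensional *-subalgebras.  The answer is yes if $\M$ has a generating set of cardinality at most $\aleph_1$, and no at every larger cardinality.  For each $\kappa \geq \aleph_2$ we construct an injective $\text{II}_1$ factor with $\kappa$ generators that does not even contain a $\sigma$-weakly dense exact $C^*$-subalgebra.  There are such factors in types $\text{II}_\infty$ and $\text{III}_\lambda$ as well.  We also exhibit a metabelian group whose von Neumann algebra is a non-hyperfinite factor.
\end{abstract}

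\maketitle

\section{Introduction}

This paper determines how large a von Neumann algebra $\M$ can be before injectivity stops implying hyperfiniteness.  The right measure of size is $\G(\M)$, the least cardinality of a generating set, as studied by Sherman (\cite{Sh}).  We prove that the implication holds when $\G(\M) \leq \aleph_1$ (Theorem \ref{T:small}).  For every $\kappa \geq \aleph_2$ it fails for a $\text{II}_1$ factor $\M_\kappa$ with $\G(\M_\kappa) = \kappa$.  In fact no von Neumann algebra containing $\M_\kappa$ with a normal conditional expectation has a $\sigma$-weakly dense exact $C^*$-subalgebra (Theorem \ref{T:main}).  A milder failure occurs among the von Neumann algebras of amenable groups (Theorem \ref{T:group}).

Let us explain the problem.  Following \cite[Section 3]{Sh}, we call $\M$ \textit{approximately finite-dimensional (AFD)}, or hyperfinite, if it is generated by an increasing net of finite-dimensional *-subalgebras.  We call $\M$ \textit{locally AFD} if each finite subset can be approximated arbitrarily well, in the $\sigma$-strong* topology, from some finite-dimensional *-subalgebra.  Murray and von Neumann showed that these conditions agree for separably-acting $\text{II}_1$ factors (\cite{MvN}), and Widom began the study of approximate finiteness without separability in the 1950s (\cite{Wi}).  By Connes's theorem and its extension to nonfactors, both conditions are equivalent to injectivity for all separably-acting algebras (\cite{C, EW, H}).  Elliott then proved that injective and locally AFD are the same with no restriction on size (\cite{E}).  This leaves the other half of Connes's theorem.

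\begin{question} \label{Q:afd}
Is every injective von Neumann algebra AFD?
\end{question}

An AFD algebra has a dense nuclear $C^*$-subalgebra, and an algebra with a dense nuclear $C^*$-subalgebra is injective (\cite{EL}).  So one may also ask for much less.

\begin{question} \label{Q:exact}
Does every injective von Neumann algebra contain a $\sigma$-weakly dense $C^*$-subalgebra that is nuclear, or at least exact?
\end{question}

Injective algebras are weakly exact.  Thus Question \ref{Q:exact} is also a test case for the problem of whether every weakly exact von Neumann algebra has a dense exact $C^*$-subalgebra (see \cite{O} and \cite[Chapter 14]{BO}).  We answer both questions negatively, and we know of no earlier answer to either.

The closest previous work concerns norm approximation.  Solving a problem of Dixmier (\cite{D}), Farah and Katsura proved that a $C^*$-algebra locally approximated by matrix algebras is a direct limit of them if its density character is at most $\aleph_1$, but not in general (\cite{FK}).  This does not decide our questions.  Their counterexamples are nuclear, and a weak closure offers many more finite-dimensional subalgebras to choose from.  Other unexpected features of nonseparable injective factors can be found in \cite{FK2, Su}.

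We use several facts about $\G$ from \cite{Sh}.  There one sees that the number of generators controls the size of the pieces into which an algebra decomposes (\cite[Theorem 2.1]{Sh}), and that a single element of a large tensor product detects only countably many tensor factors (\cite[Example 4.2(2)]{Sh}).  A decomposition related to the first observation is a preliminary step in our positive result.  Sherman uses the second to count generators; we use a similar fact to show that generators cannot be \textit{perturbed} into a good position.  The device of having one generator for each point of $\kappa$ and one tensor factor for each pair of points is borrowed from \cite{FK}, which is also the model for Sections \ref{S:small} and \ref{S:group}.  The main new ingredient is what we put in those tensor factors.  We use all of a sequence of finite quotients of a free group, so that Wassermann's obstruction to exactness (\cite{Wa}) becomes stable under perturbations of a fixed size in the 2-norm.

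Section \ref{S:prelim} collects definitions and the results we quote.  Section \ref{S:small} treats algebras with at most $\aleph_1$ generators, and Section \ref{S:main} constructs the factors $\M_\kappa$.  In Section \ref{S:group} we show that a dense nuclear $C^*$-subalgebra does not force hyperfiniteness.  The last section lists consequences and finds all values of the invariants at which the counterexamples occur.

All arguments take place in ZFC.

\section{Size and approximation in a von Neumann algebra} \label{S:prelim}

Density in a von Neumann algebra always refers to the $\sigma$-weak topology.  We write $\z(\M)$ for the center, $\R$ for the separably-acting hyperfinite $\text{II}_1$ factor, and $\|x\|_2 = \tau(x^*x)^{1/2}$ when a trace $\tau$ is understood.  The minimal $C^*$-tensor product is $\otimes$, and the von Neumann tensor product is $\vt$.  The set of two-element subsets of $S$ is $[S]^2$, and $\C = 2^{\aleph_0}$.

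Besides $\G(\M)$ we use the \textit{decomposability number} $\Dc(\M)$, the largest cardinality of an orthogonal family of nonzero projections.  A von Neumann algebra is separably-acting exactly when both invariants are countable.  We need the following further facts.

\begin{theorem} \label{T:sherman} $($\cite[Theorems 2.1, 4.1, and 6.1]{Sh}$)$
\begin{enumerate}
\item If $\M$ is infinite-dimensional, then $\aleph_0 \leq \Dc(\M) \leq \C^{\G(\M)}$, and the standard Hilbert space $L^2(\M)$ has dimension $\G(\M) \cdot \Dc(\M)$.
\item If $\N \subseteq \M$, not necessarily unitally, then $\G(\N) \leq \aleph_0 \cdot \G(\M)$.
\item For any cardinal $\mu \geq 1$, $\Dc(\ell^\infty_\mu(\M)) = \mu \cdot \Dc(\M)$.  If $\mu \leq \C^{\G(\M)}$, then $\G(\ell^\infty_\mu(\M)) = \G(\M)$.
\end{enumerate}
\end{theorem}

Call a *-algebra of operators \textit{locally finite} if each of its finite subsets lies in a finite-dimensional *-subalgebra.  Then $\M$ is AFD if and only if it has a dense locally finite *-subalgebra.  Taking algebraic sums and products, one sees that the AFD property passes to arbitrary direct sums and to tensor products.  Abelian algebras and type I factors are AFD, so all type I algebras are.

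By a \textit{tower} in $\M$ we mean the union of a chain $F_1 \subset F_2 \subset \cdots$ of unital *-subalgebras with $F_k \simeq \MM_{2^k}$.  Here is the form in which we use the separable theory.

\begin{theorem} \label{T:connes} $($\cite{C, EW, H}, see \cite[Chapter XVI]{T}$)$
Let $\PP$ be injective and separably-acting.
\begin{enumerate}
\item If $\PP$ is type $\text{II}_1$, then $\PP \simeq \R \vt \z(\PP)$.  In particular $\PP$ is generated by a tower and its center.
\item If $\PP$ is properly infinite, then $\PP$ is generated by a tower.
\end{enumerate}
\end{theorem}

A $C^*$-algebra $\A$ is \textit{exact} if $(\A \otimes \D)/(\A \otimes \J) = \A \otimes (\D/\J)$ for every $C^*$-algebra $\D$ and closed ideal $\J$.  Nuclear algebras are exact, and exactness is preserved by unitization and by tensoring with an abelian algebra (\cite{BO}).  The norm closure of a locally finite algebra is nuclear.

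The cardinal $\aleph_2$ enters only through the next well-known lemma.

\begin{lemma} \label{T:free}
Let $\kappa \geq \aleph_2$, and for each $\alpha < \kappa$ let $S_\alpha \subset \kappa$ be countable.  Then there are $\alpha < \beta < \kappa$ with $\alpha \notin S_\beta$ and $\beta \notin S_\alpha$.
\end{lemma}

\begin{proof}
The set $\omega_1 \cup \bigcup_{\alpha < \omega_1} S_\alpha$ has cardinality $\aleph_1$.  Choose $\beta$ outside it, then choose $\alpha \in \omega_1 \setminus S_\beta$.
\end{proof}

\section{Algebras with at most $\aleph_1$ generators} \label{S:small}

With $\aleph_1$ generators one can hope to build a dense locally finite subalgebra in countable stages.  The difficulty is that each stage must contain the earlier ones exactly.  As in \cite{FK}, we achieve this by conjugation.

Two standard facts will be used.  First, \textit{any two unital copies of $\MM_n$ in a von Neumann algebra are unitarily conjugate.}  Indeed, let $\{e_{ij}\}$ and $\{f_{ij}\}$ be their matrix units.  In the finite summand $e_{11}$ and $f_{11}$ have the same center-valued trace, and in the properly infinite summand both are equivalent to the identity.  So there is $v$ with $v^*v = e_{11}$ and $vv^* = f_{11}$, and $\sum_i f_{i1} v e_{1i}$ is the required unitary.

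Second, \textit{the unitaries of a dense unital locally finite *-subalgebra $\LL \subseteq \M$ are strongly* dense in the unitary group of $\M$.}  For this, write a unitary as $e^{ix}$ with $x$ self-adjoint, approximate $x$ from $\LL$ by Kaplansky's density theorem, and note that $\LL$ is closed under functional calculus.

\begin{lemma} \label{T:conj}
Let $\PP$ be separably-acting, and let $\LL \subseteq \PP$ be a dense locally finite *-subalgebra that contains a tower.  Then every tower $\bigcup F_k$ in $\PP$ is contained in $u \LL u^*$ for some unitary $u \in \PP$.
\end{lemma}

\begin{proof}
Fix a complete metric $d$ for the strong* topology on the unitary group of $\PP$.  Put $F_0 = \mathbb{C}1$ and $u_0 = 1$.  We construct unitaries $u_k$ such that
$$F_k \subseteq \LL_k := u_k \LL u_k^*, \qquad u_{k+1}u_k^* \in F_k', \qquad d(u_{k+1}, u_k) < 2^{-k}.$$

Suppose $u_k$ is given.  Some finite-dimensional subalgebra of $\LL_k$ contains both $F_k$ and a unital copy of $\MM_{2^{k+1}}$.  Conjugating within that subalgebra, we may assume that the copy contains $F_k$.  Hence $F_k' \cap \LL_k$ contains a unital copy $G$ of $\MM_2$.  Choose a unitary $v \in F_k' \cap \PP$ with $vGv^* = F_k' \cap F_{k+1}$.

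If $\{e_{ij}\}$ are matrix units for $F_k$, the normal projection $x \mapsto 2^{-k} \sum e_{ij} x e_{ji}$ of $\PP$ onto $F_k' \cap \PP$ preserves $\LL_k$.  Therefore $F_k' \cap \LL_k$ is dense in $F_k' \cap \PP$, and it contains a unitary $w$ so close to $v$ that $u_{k+1} = vw^*u_k$ satisfies $d(u_{k+1}, u_k) < 2^{-k}$.  Now $\LL_{k+1} = v \LL_k v^*$ contains $F_k$ and $vGv^*$, so it contains $F_{k+1}$.

Let $u = \lim u_k$.  For each $k$ the unitary $uu_k^*$ commutes with $F_k$, and so $F_k \subseteq (uu_k^*) \LL_k (uu_k^*)^* = u \LL u^*$.
\end{proof}

\begin{theorem} \label{T:small}
An injective von Neumann algebra $\M$ with $\G(\M) \leq \aleph_1$ is AFD.  Consequently so is any direct sum of such algebras.
\end{theorem}

\begin{proof}
By dimension theory, $\M$ is a direct sum of algebras $\B(\ell^2_\mu) \vt \N$ with $\N$ $\sigma$-finite (as in \cite[Section 8]{Sh}).  Each $\N$ is a corner of $\M$, so it is injective, and $\G(\N) \leq \aleph_1$ by Theorem \ref{T:sherman}(2).  It suffices to show that $\N$ is AFD.  Type I summands cause no trouble, so \textit{we assume that $\N$ is either type $\text{II}_1$ or properly infinite.}  In particular it contains a tower.

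Let $Z$ be the linear span of the central projections of $\N$.  For a tower $\T$, the span $\T Z$ of products is a locally finite *-algebra.  We establish three claims.

\underline{Every countable subset of $\N$ lies in a separably-acting subalgebra $\PP$ that is generated by a} \underline{tower and some central projections of $\N$}:  We may enlarge the countable set $X$ so that it contains the matrix units of a tower.

Suppose that $\N$ is properly infinite.  Add to $X$ two isometries with orthogonal ranges.  Fix a faithful normal state $\varphi$, and let $\PP$ be generated by $\bigcup_{t \in \mathbb{Q}} \sigma^\varphi_t(X)$.  This algebra is invariant under the modular group, so by Takesaki's theorem it is the range of a conditional expectation and hence injective.  It is properly infinite, countably-generated, and $\sigma$-finite.  Now apply Theorem \ref{T:connes}(2).

Suppose that $\N$ is type $\text{II}_1$, with faithful normal tracial state $\tau$ and center-valued trace $T$.  Put $\PP_0 = W^*(X)$.  Given a countably-generated $\PP_n$, choose a countable $\|\cdot\|_2$-dense subset $Y_n \subset \PP_n$.  By Dixmier's averaging theorem, there is a countable set of unitaries in $\N$ such that for each $y \in Y_n$, $T(y)$ is a norm limit of convex combinations of conjugates of $y$ by these unitaries.  Adjoin them to $\PP_n$ to get $\PP_{n+1}$, and let $\PP = W^*(\bigcup \PP_n)$.  If $z \in \z(\PP)$ and $y \in \bigcup Y_n$, then $\|z - T(y)\|_2 \leq \|z - y\|_2$.  It follows that $\z(\PP) \subseteq \z(\N)$.  The algebra $\PP$ is separably-acting, and it is injective because it is the range of a trace-preserving expectation.  It is type $\text{II}_1$ because it is finite and contains a tower.  Now apply Theorem \ref{T:connes}(1).

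\underline{For a tower $\T$ and $x \in \N$, there is a tower $\T'$ with $\T Z \subseteq \T' Z$ and $x \in W^*(\T' Z)$}:  By the first claim, there are a separably-acting $\PP$ containing $\T$ and $x$, and a tower $\T_1 \subset \PP$, such that $\LL = \T_1(Z \cap \PP)$ is dense in $\PP$.  Lemma \ref{T:conj} gives a unitary $u \in \PP$ with $\T \subseteq u \LL u^*$.  Take $\T' = u \T_1 u^*$.

\underline{The union of an increasing sequence of algebras of the form $\T Z$ has the same form}:  A diagonal argument writes the union as $\bigcup G_n Z$, where $G_n$ is a unital copy of $\MM_{2^{k_n}}$, $k_n < k_{n+1}$, and $G_n Z \subseteq G_{n+1}Z$.  The algebras $G_n$ and $G_{n+1}$ lie in a finite-dimensional subalgebra of $G_{n+1}Z$.  So we may successively replace $G_{n+1}$ by a conjugate that contains $G_n$, without changing $G_{n+1}Z$.  Then $\bigcup G_n$ is a tower.

To finish, let $\{x_\alpha\}_{\alpha < \omega_1}$ generate $\N$.  Using the second claim at successors and the third at limits, choose towers $\T_\alpha$ $(\alpha < \omega_1)$ such that the algebras $\T_\alpha Z$ increase and $x_\alpha \in W^*(\T_{\alpha+1} Z)$.  Their union is locally finite and dense.
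\end{proof}

\section{An injective factor with no dense exact $C^*$-subalgebra} \label{S:main}

Wassermann proved that the full $C^*$-algebra of $\F_2$ is not exact by comparing the finite quotients of $\F_2$ with its regular representation (\cite{Wa}).  We begin with a version of his argument.

Let $g, h$ be free generators of $\F_2$.  Choose a decreasing sequence of finite-index normal subgroups with trivial intersection, and let $G_k$ $(k \geq 1)$ be the quotients.  Let $\D_k = C^*(G_k)$, with canonical trace $\tr_k$, and let $a_k, b_k \in \D_k$ be the images of $g,h$.  Set
$$\D = \sum\nolimits^\oplus_k \D_k, \qquad a = (a_k)_k, \qquad b = (b_k)_k,$$
where the sum is an $\ell^\infty$-sum.  Write $e_k \in \D$ for the unit of $\D_k$.

\begin{lemma} \label{T:wass}
Let $Y_1, Y_2$ be contractions in a unital exact $C^*$-algebra $\A$.  For each $k$, let $\omega_k$ be a state on $\A \otimes \D_k$ whose restriction to $\D_k$ is $\tr_k$.  Then
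$$\inf\nolimits_k \re \omega_k(Y_1 \otimes a_k + Y_2 \otimes b_k) \leq \sqrt{3}.$$
\end{lemma}

\begin{proof}
View each $\omega_k$ as a state on $\A \otimes \D$, and let $\omega$ be their limit along a free ultrafilter.  The restriction of $\omega$ to $\D$ is a trace $\tr$.  Let $\J = \{x \in \D \mid \tr(x^*x) = 0\}$.  By Cauchy-Schwarz, $\omega$ vanishes on $\A \otimes \J$.  By exactness it therefore defines a state on $\A \otimes (\D/\J)$.

The trace $\tr$ is faithful on $\D/\J$ and vanishes on every nontrivial reduced word in $a$ and $b$.  So the images of $a$ and $b$ generate $C^*_r(\F_2)$, and
$$\re \omega(Y_1 \otimes a + Y_2 \otimes b) \leq \|\re(Y_1 \otimes \lambda(g) + Y_2 \otimes \lambda(h))\|.$$
The right-hand side does not decrease when $Y_1$ and $Y_2$ are dilated to unitaries.  For unitaries, Fell's absorption principle shows that it equals $\frac12\|\lambda(g) + \lambda(g)^* + \lambda(h) + \lambda(h)^*\|$, which is $\sqrt3$ by Kesten's theorem (\cite{K}).
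\end{proof}

Now we construct the factors.  Give $\D$ the trace $\sum 2^{-k} \tr_k$.  As a countable direct sum of matrix algebras, it has a unital trace-preserving embedding into $\R$, and we regard it as a subalgebra.  Then $\tau(e_k) = 2^{-k}$.  For $n \neq 0$ we have $\tr_k(a_k^n) = \tr_k(b_k^n) = 0$ for large $k$, so
\begin{equation} \label{E:nonscalar}
|\tau(a^n)| < 1 \quad \text{ and } \quad |\tau(b^n)| < 1.
\end{equation}

Let $\kappa$ be an uncountable cardinal.  For each $p \in [\kappa]^2$ take a copy $\R_p$ of $\R$.  When $p = \{\alpha, \beta\}$ with $\alpha < \beta$, let $w_{\alpha \beta}$ and $w_{\beta \alpha}$ be the copies in $\R_p$ of $a$ and $b$, respectively, and let $e_k^{p}$ be the copy of $e_k$.  For a finite set $S \subset \kappa$, define
$$\M(S) = \Big( \overline{\bigotimes}_{p \in [S]^2} \R_p \Big) \vt L(\mathbb{Z}^S),$$
with the product trace.  Denote the canonical generators of $L(\mathbb{Z}^S)$ by $z^S_\alpha$ $(\alpha \in S)$.

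For $S \subseteq T$ we map $\M(S)$ into $\M(T)$ by the identity on each $\R_p$ and
\begin{equation} \label{E:connect}
z^S_\alpha \mapsto z^T_\alpha \prod_{\beta \in T \setminus S} w_{\alpha \beta}.
\end{equation}
The $w_{\alpha \beta}$ with $\alpha \in S$ and $\beta \in T \setminus S$ lie in distinct tensor factors, none of them indexed by $[S]^2$.  So the unitaries on the right of \eqref{E:connect} commute with each other and with the $\R_p$ for $p \in [S]^2$.  A nontrivial monomial in them, multiplied by an element of the tensor product of these $\R_p$, has trace zero because of the $z^T_\alpha$.  Hence the map extends to a trace-preserving normal embedding.  These embeddings are compatible with composition.

Let $\M_\kappa$ be the weak closure of the direct limit in the GNS representation of its trace $\tau$.  We identify each $\M(S)$ with its image and put $u_\alpha = z_\alpha^{\{\alpha\}}$.  For $p = \{\alpha, \beta\}$, inside $\M(p) = \R_p \vt L(\mathbb{Z}^2)$ we have
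\begin{equation} \label{E:pair}
u_\alpha = w_{\alpha \beta} \, z^p_\alpha, \qquad u_\beta = w_{\beta \alpha} \, z^p_\beta.
\end{equation}
In particular $u_\alpha$ and $u_\beta$ commute with every $e^p_k$.

\begin{proposition} \label{T:factor}
The algebra $\M_\kappa$ is an injective $\text{II}_1$ factor with $\G(\M_\kappa) = \kappa$.
\end{proposition}

\begin{proof}
Let $E_S$ be the trace-preserving expectation onto $\M(S)$.  These maps converge to the identity pointwise in $\|\cdot\|_2$.  Each $\M(S)$ is AFD, hence semidiscrete, so $\M_\kappa$ is semidiscrete and therefore injective (\cite{EL}).

Let $x$ be central.  Then $E_T(x) \in \z(\M(T)) = L(\mathbb{Z}^T)$ for every finite $T$.  Fix $S$ and a nonzero $n \in \mathbb{Z}^S$, and let $z = \prod_{\alpha \in S} (z^S_\alpha)^{n_\alpha}$.  For $T \supseteq S$, \eqref{E:connect} gives
$$|\tau(xz)| = |\tau(E_T(x)z)| \leq \|x\| \prod_{\alpha \in S, \; \beta \in T \setminus S} |\tau(w_{\alpha \beta}^{n_\alpha})|.$$
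By \eqref{E:nonscalar} this tends to zero as $T$ grows.  Thus every $E_S(x)$ is a scalar, and so is $x$.

Clearly $\G(\M_\kappa) \leq \kappa$.  The $u_\alpha$ are orthonormal in $L^2(\M_\kappa)$ and $\Dc(\M_\kappa) = \aleph_0$, so the reverse inequality follows from Theorem \ref{T:sherman}(1).
\end{proof}

Each pair $u_\alpha, u_\beta$ generates an injective algebra, but under the projections $e_k^{p}$ the pair looks more and more free as $k$ increases.  One would like to discard these small projections by perturbing $u_\alpha$ and $u_\beta$.  The next proof shows that a perturbation of $u_\alpha$ can react to them for only countably many $\beta$.

\begin{theorem} \label{T:main}
Let $\kappa \geq \aleph_2$, and let $\N$ be a von Neumann algebra that contains $\M_\kappa$ as the range of a normal conditional expectation.  Then no *-homomorphism from an exact $C^*$-algebra into $\N$ has dense range.  In particular $\M_\kappa$ has no dense exact $C^*$-subalgebra and is not AFD.
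\end{theorem}

\begin{proof}
Suppose that $\A$ is exact and $\pi: \A \to \N$ has dense range.  After unitizing we may assume that $\A$ and $\pi$ are unital.  Let $E: \N \to \M_\kappa$ be the expectation, which need not be faithful.  Let $(\h, \Omega)$ be the GNS space and vector of the normal state $\tau \circ E$.

By Kaplansky's density theorem, for each $\alpha < \kappa$ there is a contraction $y_\alpha \in \A$ such that
$$d_\alpha := E\big( (\pi(y_\alpha) - u_\alpha)^*(\pi(y_\alpha) - u_\alpha) \big) \quad \text{ satisfies } \quad \tau(d_\alpha) < 1/64.$$

\underline{Choosing a pair}:  For fixed $\alpha$ and $k$, the elements $e_k^{\{\alpha, \beta\}} - 2^{-k}1$ $(\beta \neq \alpha)$ have trace zero and lie in distinct tensor factors.  So they are pairwise orthogonal in $L^2(\M_\kappa)$, and $d_\alpha$ is orthogonal to all but countably many of them.  Hence there is a countable set $S_\alpha \ni \alpha$ such that
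$$\tau\big(d_\alpha e_k^{\{\alpha, \beta\}}\big) = 2^{-k} \tau(d_\alpha) \qquad \text{ for all $k$ and all $\beta \notin S_\alpha$.}$$
Take $\alpha < \beta$ as in Lemma \ref{T:free}, and put $p = \{\alpha, \beta\}$.  From now on we identify $\D$ with its copy in $\R_p$, so that $w_{\alpha \beta} = a$, $w_{\beta \alpha} = b$, and $e^p_k = e_k$.  The unit vectors $\Omega_k = 2^{k/2} e_k \Omega$ satisfy
\begin{equation} \label{E:uniform}
\|(\pi(y_\gamma) - u_\gamma) \Omega_k\|^2 = 2^k \tau(d_\gamma e_k) = \tau(d_\gamma) < 1/64 \qquad (\gamma \in p, \; k \geq 1).
\end{equation}
The point is that this bound does not depend on $k$.

\underline{Constructing states}:  For $x \in \M_\kappa$, define $r(x)$ on $\h$ by $r(x) y \Omega = yx\Omega$ $(y \in \N)$.  Since $E$ is an $\M_\kappa$-bimodule map and $\tau$ is a trace, $r(x)$ is bounded and $r(x)^* = r(x^*)$.  The map $r$ is anti-multiplicative, and its range commutes with $\N$.

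The subspace $r(e_k)\h$ contains $\Omega_k$ and carries three commuting unital representations:
\begin{itemize}
\item $\A$ acts through $\pi$;
\item $C(\mathbb{T}^2)$ acts by sending the coordinate functions $\zeta_1, \zeta_2$ to $r(z^p_\alpha)^*, r(z^p_\beta)^*$;
\item $\D_k$ acts by sending each group element $s \in G_k \subset \D_k$ to $r(s)^*$.
\end{itemize}
As $C(\mathbb{T}^2) \otimes \D_k$ is nuclear, they combine to a representation of $(\A \otimes C(\mathbb{T}^2)) \otimes \D_k$.  Let $\omega_k$ be the vector state given by $\Omega_k$.  For $s \in G_k$ we have $\omega_k(s) = 2^k \tau(s^*) = \tr_k(s)$, so $\omega_k$ restricts to $\tr_k$ on $\D_k$.

\underline{The contradiction}:  Set $Y_1 = y_\alpha \otimes \zeta_1$ and $Y_2 = y_\beta \otimes \zeta_2$.  These are contractions in the exact algebra $\A \otimes C(\mathbb{T}^2)$.  By \eqref{E:pair}, $Y_1 \otimes a_k$ acts on $r(e_k)\h$ as $\pi(y_\alpha) r(u_\alpha)^*$.  Also $r(u_\alpha)\Omega_k = u_\alpha \Omega_k$, because $u_\alpha$ commutes with $e_k$.  So \eqref{E:uniform} gives
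$$\re \omega_k(Y_1 \otimes a_k) = \re \langle \pi(y_\alpha) \Omega_k, u_\alpha \Omega_k \rangle > 7/8.$$
In the same way $\re \omega_k(Y_2 \otimes b_k) > 7/8$.  Since $7/4 > \sqrt3$, this contradicts Lemma \ref{T:wass}.
\end{proof}

\begin{remark}
Every von Neumann subalgebra of $\M_\kappa$ is injective, so by Theorem \ref{T:small} those with at most $\aleph_1$ generators are AFD.  Thus $\M_{\aleph_2}$ is generated by an increasing \textit{chain} of AFD subalgebras without being AFD itself.
\end{remark}

\section{Hyperfiniteness and amenable groups} \label{S:group}

For a countable amenable group $\Gamma$, Connes's theorem says that $L(\Gamma)$ is AFD.  For an uncountable amenable group, $L(\Gamma)$ still has the dense nuclear subalgebra $C^*_r(\Gamma)$, so the obstruction in Section \ref{S:main} is not available.  We replace it by a tracial adaptation of the idea in \cite{FK}: two reflections meeting at a continuously varying angle.

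\begin{theorem} \label{T:group}
For every $\kappa \geq \aleph_2$ there is a metabelian ICC group $\Gamma$ of cardinality $\kappa$ such that the $\text{II}_1$ factor $L(\Gamma)$ is not AFD.
\end{theorem}

\begin{proof}
Let $K$ be the group of invertible affine maps of $\mathbb{Q}$, which is metabelian and ICC.  The involutions $s(x) = -x$ and $t(x) = 1 - x$ generate an infinite dihedral subgroup $D_\infty$.

We work in the full direct product of copies $K_p$ of $K$, indexed by $p \in [\kappa]^2$.  For $\alpha < \kappa$, define an involution $g_\alpha$ in this product as follows.  Its coordinate at $\{\alpha, \beta\}$ is $s$ if $\alpha < \beta$ and $t$ if $\alpha > \beta$, and its coordinates at pairs not containing $\alpha$ are trivial.  Let $\Gamma$ be generated by all the $K_p$ and all the $g_\alpha$.  It is metabelian and has cardinality $\kappa$.  An element with a nontrivial coordinate at $p$ has infinitely many conjugates under $K_p$, so $\Gamma$ is ICC.

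Suppose that $\LL \subseteq L(\Gamma)$ is dense and locally finite.  Choose contractions $y_\alpha \in \LL$ with $\|y_\alpha - \lambda(g_\alpha)\|_2 < 1/4$.

Fix $\alpha$.  For any $g \in \Gamma$, the coordinate of $g$ at $\{\alpha, \beta\}$ is a power of that of $g_\alpha$ for all but finitely many $\beta$.  (This holds for the generators and is preserved by products and inverses.)  The Fourier support of $y_\alpha$ is countable, so there is a countable set $S_\alpha$ containing the exceptional $\beta$ for all $g$ in that support.  Take $\alpha < \beta$ as in Lemma \ref{T:free}, and put $p = \{\alpha, \beta\}$.

We have $\Gamma = K_p \times \Gamma'$, where $\Gamma'$ consists of the elements with trivial coordinate at $p$.  Writing $\N = L(\Gamma')$, the choice of $p$ gives
\begin{equation} \label{E:legs}
y_\alpha, \lambda(g_\alpha) \in C^*(\lambda(s)) \otimes \N, \qquad y_\beta, \lambda(g_\beta) \in C^*(\lambda(t)) \otimes \N.
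\end{equation}
The left-hand tensor factors here are two-dimensional, so all four elements belong to the $C^*$-algebra $C^*_r(D_\infty) \otimes \N$.  Away from $p$ the involutions $g_\alpha$ and $g_\beta$ have disjoint supports, so $(g_\alpha g_\beta)^2 = (st)^2 \in K_p$.

Because $D_\infty$ is amenable, for each real $\theta$ there is a *-homomorphism $\rho_\theta: C^*_r(D_\infty) \to \MM_2$ with
$$\rho_\theta(\lambda(s)) = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad \rho_\theta(\lambda(t)) = \begin{pmatrix} \cos \theta & \sin \theta \\ \sin \theta & -\cos \theta \end{pmatrix}.$$
Let $\tau_\theta$ be the composition of $\rho_\theta \otimes \text{id}$ with the tracial state of $\MM_2 \otimes \N$.  Both reflections have trace zero, so $\tau_\theta$ agrees with $\tau$ on each of the two algebras in \eqref{E:legs}.  Hence $y_\alpha$ and $y_\beta$ are within $1/4$ of $\lambda(g_\alpha)$ and $\lambda(g_\beta)$ in the 2-norm of every $\tau_\theta$.  Since $\tau_\theta(\lambda(g_\alpha g_\beta)^2) = \cos 2\theta$, replacing four factors one at a time gives
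$$|\tau_\theta((y_\alpha y_\beta)^2) - \cos 2\theta| < 1.$$
In particular $\tau_0$ and $\tau_{\pi/2}$ differ on $F = C^*(y_\alpha, y_\beta)$.

On the other hand, for each projection $q \in F$ the map $\theta \mapsto (\rho_\theta \otimes \text{id})(q)$ is a norm-continuous path of projections, so $\tau_\theta(q)$ is constant.  As $F \subseteq \LL$ is finite-dimensional, it is spanned by its projections.  This is a contradiction.
\end{proof}

So neither of the implications
$$\text{AFD} \quad \Rightarrow \quad \text{has a dense nuclear $C^*$-subalgebra} \quad \Rightarrow \quad \text{injective}$$
can be reversed for $\text{II}_1$ factors with $\aleph_2$ generators, although both can be reversed for all von Neumann algebras with fewer.

\section{Consequences, and the range of the invariants} \label{S:range}

Theorem \ref{T:main} was stated for algebras containing $\M_\kappa$ in order to rule out the usual remedies, such as amplifying or passing to a larger algebra.

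\begin{corollary} \label{T:cons}
Let $\kappa \geq \aleph_2$.
\begin{enumerate}
\item For no nonzero von Neumann algebra $\N$ does $\M_\kappa \vt \N$ have a dense exact $C^*$-subalgebra.
\item In each of the types $\text{II}_1$, $\text{II}_\infty$, and $\text{III}_\lambda$ $(0 \leq \lambda \leq 1)$, there is a $\sigma$-finite injective factor with $\G = \kappa$ and no dense exact $C^*$-subalgebra.
\item The factor $\M_\kappa$ has no unital embedding into a finite AFD algebra, or into $L(\Gamma)$ for an exact discrete group $\Gamma$ of any cardinality.
\item The factor $\M_\kappa$ is not a direct summand of the double dual of any exact $C^*$-algebra.
\item There is a nuclear $C^*$-algebra whose double dual is not AFD.
\end{enumerate}
\end{corollary}

\begin{proof}
(1): Slicing by a normal state of $\N$ is a normal conditional expectation onto $\M_\kappa$.

(2): Tensor $\M_\kappa$ with $\mathbb{C}$, with $\B(\ell^2)$, or with a separably-acting injective factor of type $\text{III}_\lambda$, and use (1).  The value of $\G$ is unchanged, by Theorem \ref{T:sherman}(2).

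(3): A normal tracial state on the larger algebra restricts to $\tau$ and induces a normal conditional expectation onto $\M_\kappa$.  Both kinds of algebra have dense exact $C^*$-subalgebras.

(4): If $\M_\kappa \simeq z\A^{**}$ for a central projection $z$, then $x \mapsto zx$ maps $\A$ onto a dense subalgebra.

(5): Take $C^*_r(\Gamma)$ for $\Gamma$ as in Theorem \ref{T:group}.  Its double dual has $L(\Gamma)$ as a direct summand, and direct summands of AFD algebras are AFD.
\end{proof}

In particular, a weakly exact von Neumann algebra need not have a dense exact $C^*$-subalgebra.  Our examples say nothing about that problem for separably-acting algebras.

Finally, the invariants of the counterexamples are subject to no constraints beyond Theorem \ref{T:small} and those valid for all infinite-dimensional von Neumann algebras.  This should be compared with the description of the full range of $(\G, \Dc)$ in \cite[Theorem 4.3]{Sh}.

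\begin{theorem} \label{T:range}
For cardinals $\kappa$ and $\mu$, the following are equivalent:
\begin{enumerate}
\item $\kappa \geq \aleph_2$ and $\aleph_0 \leq \mu \leq \C^\kappa$;
\item some injective $\M$ with $\G(\M) = \kappa$ and $\Dc(\M) = \mu$ has no dense exact $C^*$-subalgebra;
\item some injective $\M$ with $\G(\M) = \kappa$ and $\Dc(\M) = \mu$ is not AFD.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): The algebra $\ell^\infty_\mu(\M_\kappa)$ is injective.  It has the required invariants by Proposition \ref{T:factor} and Theorem \ref{T:sherman}(3), and Corollary \ref{T:cons}(1) applies to it.

(2) $\Rightarrow$ (3): The norm closure of a dense locally finite subalgebra would be exact.

(3) $\Rightarrow$ (1): Combine Theorem \ref{T:small} with Theorem \ref{T:sherman}(1).
\end{proof}

\end{document}
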